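# Coorbit spaces without unconditional bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Molecular decompositions identify a coorbit space with a complemented subspace of a solid sequence space. This paper shows that the redundancy in this description cannot be removed in general. In every dimension there is a reflexive modulation space that has no unconditional basis and is not even isomorphic to a complex Banach lattice. The obstruction is the Chern number of the reproducing kernel. In addition, it is shown that the local maximal function can always be omitted from the definition of a quasi-Banach coorbit space, which solves a problem of van Velthoven and Voigtlaender.

## 1. Introduction

Let $\pi$ be an integrable, possibly projective, unitary representation of a locally compact group $G$, and write $V_gf(x)=\langle f,\pi(x)g\rangle$ for an analyzing vector $g$. Coorbit theory [FG] assigns to a solid, translation-invariant Banach function space $Y$ on $G$ the space
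$$\operatorname{Co}(Y)=\{f: V_gf\in Y\}.$$
Its basic structural result is that $\operatorname{Co}(Y)$ is isomorphic to a complemented subspace of a solid sequence space $Y_{\rm seq}(\Lambda)$, where $\Lambda\subseteq G$ is discrete. In [VV], this was proved for quasi-Banach spaces by means of dual frames of molecules, with the condition $V_gf\in Y$ imposed on a local maximal function of $V_gf$.

This paper decides whether the redundancy and the maximal function are needed. The first is needed, and the second is not.

### Motivation

In the classical examples, frames can be replaced by bases. Wavelets are unconditional bases of separable Besov and Triebel–Lizorkin spaces, and Wilson systems are unconditional bases of the usual separable modulation spaces [FGW]. By Pełczyński's theorem, every infinite-dimensional $\operatorname{Co}(L^p)$ with $1\le p<\infty$ is isomorphic to $\ell^p$. It is thus natural to ask whether every separable, reflexive coorbit space has an unconditional basis.

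### Related work

Theorems of Balian–Low type exclude bases that lie in an orbit [EV] or are uniformly localized [GM, LuT]. They say nothing about arbitrary bases, and Wilson systems show that such restrictions can be circumvented. I know of no earlier separable, reflexive coorbit space without an unconditional basis.

The question is a concrete case of the classical problem whether complemented subspaces inherit unconditional bases [LT, Vol. I, §1.d]. The analogue for Banach lattices has a nonseparable counterexample [HMST]. As I recall, a negative solution for unconditional bases, inside an $\ell^2$-sum of finite-dimensional $\ell^p$-spaces, was announced by A. Acuaviva in 2026. I have not been able to consult that work and claim no priority for the abstract problem.

Two ingredients below are borrowed. Sums of finite-dimensional spaces with exponents tending to $2$ were used by Figiel [F] and Szarek [S]. The cochains of Section 4 are of the kind used in [C, CM] and, for Chern numbers of projections, in [BES, K].

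That the maximal function can be omitted was known for Banach spaces [FG] and for particular quasi-Banach spaces, see [GS, R]. The general case is posed as an open problem in [VV, Remark 4.12].

### Contributions

For the Schrödinger representation of $\mathbb R^{2d}$, the coorbit spaces are the modulation spaces, and $\operatorname{Co}(L^r)=M^r(\mathbb R^d)$. The main result is the following.

**Theorem 1.1.** *For every $d\ge1$ there is a solid Banach function space $Y$ on $\mathbb R^{2d}$, on which translations act with polynomially growing norms, such that the modulation space $X=\operatorname{Co}(Y)$ has the following properties.*

1. *$X$ is separable and reflexive, and $L^2(\mathbb R^d)\hookrightarrow X\hookrightarrow M^r(\mathbb R^d)$ for all $r>2$.*
2. *$X$ is isomorphic to a complemented subspace of a space with an unconditional basis.*
3. *$X$ is not isomorphic to any complex Banach lattice. In particular, it has no unconditional basis and is not isomorphic to any solid Banach sequence space.*

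No localization is assumed of the hypothetical basis. Instead, $Y$ is built so that *every* bounded operator on $X$ is localized in an averaged sense. The role of the scalar field depends on the dimension.

**Theorem 1.2.** *Regard the space $X$ of Theorem 1.1 as a real Banach space. If $d=1$, it has an unconditional basis. If $d$ is even, it is not isomorphic to any real Banach lattice.*

The last result holds for all groups. Its terminology is recalled in Section 6.

**Theorem 1.3.** *Let $w$ be a $p$-weight, let $Y$ be an $L^p_w$-compatible quasi-Banach function space, and let $g$ be admissible with $V_gg\in W(L^p_w)$. Then $\operatorname{Co}(Y)=\{f\in\mathcal R_w:V_gf\in Y\}$ and $\|f\|_{\operatorname{Co}(Y)}\asymp\|V_gf\|_Y$.*

I do not know whether translations can be made isometric in Theorem 1.1.

### Overview

Section 2 constructs $Y$, and Section 3 proves the localization of bounded operators. Theorems 1.1, 1.2 and 1.3 are proved in Sections 4, 5 and 6, respectively. Section 6 is independent of the others.

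## 2. A translation-invariant function space

This section defines $Y$. Outside a sparse collection of cubes, its norm is the $L^2$-norm. Cubes of equal size are coupled by a mixed norm whose exponents record the position within the cube.

### 2.1. General notation

Put $n=2d$, and let $|\cdot|$ denote the maximum norm on $\mathbb R^n$ and $\mathbb R^{n+1}$. In Sections 2–5, implied constants depend only on $d$ unless stated otherwise.

Let $g(t)=2^{d/4}e^{-\pi\|t\|_2^2}$ and $g_z(t)=e^{2\pi i\xi\cdot(t-x/2)}g(t-x)$ for $z=(x,\xi)\in\mathbb R^n$. Write $Vf(z)=\langle f,g_z\rangle$ and $\Phi(z)=e^{-\pi\|z\|_2^2/2}$. For $w=(y,\eta)$,
$$K(z,w):=\langle g_w,g_z\rangle=e^{\pi i(x\cdot\eta-\xi\cdot y)}\Phi(z-w).\tag{2.1}$$
The map $V$ is isometric on $L^2$. The operator $V^*F=\int F(w)g_w\,dw$ satisfies $V^*V=\mathrm{id}$ on $\mathcal S'$ and $|VV^*F|\le|F|*\Phi$; see [G, Chapters 3 and 11].

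### 2.2. Mixed norms

Let $\chi(t)=\min\{1,\max\{t,0\}\}$, and define $u=(u_0,\dots,u_n):\mathbb R^n\to[0,1]^{n+1}$ by
$$u_0(x)=\chi(2-|x|),\qquad u_j(x)=\chi(3-|x|)\chi(x_j)\quad(1\le j\le n).$$
This map is $2$-Lipschitz and vanishes for $|x|\ge3$. Moreover,
$$\text{for every }x,\text{ some coordinate of }u(x)\text{ equals }0\text{ or }1.\tag{2.2}$$
Indeed, $u_0$ is such a coordinate unless $1<|x|<2$. In that case, take $u_j$ with $|x_j|>1$.

Set
$$s=18(n+1)^2(n+2),\qquad L_1=3,\qquad L_{m+1}=L_m^s,\qquad T_m=18(n+2)\log L_m .$$
Let $N_0=3$, and choose integers $N_m$ with $\log N_m\ge2(n+1)^2T_m\log N_{m-1}$. For $x\in\mathbb R^n$ and $0\le l\le n$, define $p_l=p_l(m,x)$ by
$$\frac12-\frac1{p_l}=\frac{T_m}{\log N_m}\sum_{j\ge l}u_j(x/L_m).$$
Then
$$p_0\ge\dots\ge p_n\ge2,\qquad \frac12-\frac1{p_0}\le\frac1{2(n+1)\log N_{m-1}}.\tag{2.3}$$
Let $I_m=\{1,\dots,N_m\}^{n+1}$, with elements $k=(k_0,\dots,k_n)$. For $v\in\mathbb C^{I_m}$, define $\|v\|_{m,x}$ by taking the $\ell^{p_0}$-norm in $k_0$, then the $\ell^{p_1}$-norm in $k_1$, and so on.

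**Lemma 2.1.** *The following hold.*

1. *$\|v\|_{m,x}\le\|v\|_2\le L_m^s\|v\|_{m,x}$, and $\|v\|_{m,x}=\|v\|_2$ if $|x|\ge3L_m$.*
2. *If $|x-y|\le L_m$, then $\|v\|_{m,x}\le(e+|x-y|)^{2s}\|v\|_{m,y}$.*
3. *For $0\le i\le n$ and $v_1,\dots,v_\nu\in\mathbb C^{I_m}$,*
$$\Big(\sum_j\|v_j\|_{m,x}^2\Big)^{1/2}\le\nu^{\frac12-\frac1{p_i}}\prod_{l<i}N_m^{\frac1{p_i}-\frac1{p_l}}\ \Big\|\Big(\sum_j|v_j|^2\Big)^{1/2}\Big\|_{m,x}.$$

*Proof.* Lowering one exponent from $p$ to $p'$ multiplies a mixed norm by a factor between $1$ and $N_m^{1/p'-1/p}$. Since $(n+1)^2T_m=s\log L_m$, this gives (1). It also gives (2) with the constant $\exp(2s|x-y|L_m^{-1}\log L_m)$. This constant is at most $(e+|x-y|)^{2s}$, because $t^{-1}\log t$ decreases for $t\ge e$.

For (3), let $\|\cdot\|'$ be obtained by lowering $p_0,\dots,p_{i-1}$ to $p_i$. All its exponents are at most $p_i$, so Minkowski's inequality yields
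$$\Big(\sum_j(\|v_j\|')^{p_i}\Big)^{1/p_i}\le\Big\|\Big(\sum_j|v_j|^{p_i}\Big)^{1/p_i}\Big\|'\le\Big\|\Big(\sum_j|v_j|^2\Big)^{1/2}\Big\|'.$$
Now apply Hölder's inequality in $j$ and compare the two norms as above. ∎

### 2.3. The function space

Choose points $a_{m,k}\in\mathbb Z^n$, for $m\ge1$ and $k\in I_m$, such that the cubes $a_{m,k}+[-5L_m,5L_m]^n$ are pairwise disjoint. Put $Q_m=[-4L_m,4L_m]^n$, and let $\Omega$ be the complement of the union of all $a_{m,k}+Q_m$. The space $Y$ consists of all measurable $F$ for which
$$\|F\|_Y^2=\int_\Omega|F|^2+\sum_{m\ge1}\int_{Q_m}\big\|\big(F(a_{m,k}+x)\big)_{k\in I_m}\big\|_{m,x}^2\,dx\tag{2.4}$$
is finite. By Lemma 2.1(1), $Y$ is an $\ell^2$-sum of spaces whose norms are equivalent to $L^2$-norms. Hence it is a solid, separable, reflexive Banach space in which dominated convergence holds. Also $\|F\|_Y\le\|F\|_{L^2}$.

**Lemma 2.2.** *For $F\in Y$, $h\in\mathbb R^n$ and $r>2$,*
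$$\|F(\cdot-h)\|_Y\le(e+|h|)^{3s}\|F\|_Y,\qquad\Big(\sum_{j\in\mathbb Z^n}\|F\|^r_{L^2(j+[0,1]^n)}\Big)^{1/r}\lesssim_r\|F\|_Y .$$

*Proof.* Define $\|F\|_h$ by (2.4), with $\|\cdot\|_{m,x}$ replaced by $\|\cdot\|_2$ whenever $L_m<|h|$. Then $\|F\|_Y\le\|F\|_h\le(e+|h|)^s\|F\|_Y$.

For the remaining $m$, let $C_m=[-3L_m,3L_m]^n$ and $D_m=C_m\cup(C_m+h)$. Both $D_m$ and $D_m-h$ lie between $C_m$ and $Q_m$. The mixed norms are Euclidean off $C_m$. Thus either set may replace $Q_m$ in the formula for $\|\cdot\|_h$, if $\Omega$ is enlarged accordingly. Use $D_m$ for $F(\cdot-h)$ and $D_m-h$ for $F$. A change of variables and Lemma 2.1(2) give $\|F(\cdot-h)\|_h\le(e+|h|)^{2s}\|F\|_h$, which proves the first estimate.

By (2.3), $\|v\|_{m,x}\ge\|v\|_r$ for all but finitely many $m$. For these $m$ and every unit cube $D\subseteq Q_m$, Minkowski's inequality gives
$$\Big(\sum_k\|F\|^r_{L^2(a_{m,k}+D)}\Big)^{2/r}\le\int_D\|(F(a_{m,k}+x))_k\|^2_{m,x}\,dx .$$
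Sum over $D$ and $m$, and use Lemma 2.1(1) for the finitely many exceptions. ∎

In particular, convolution with a rapidly decreasing function is bounded on $Y$.

### 2.4. The modulation space

Let $X=\{f\in\mathcal S'(\mathbb R^d):Vf\in Y\}$, with $\|f\|_X=\|Vf\|_Y$. By Lemma 2.2 and [VV, Corollaries 3.9 and 4.10, Proposition 4.11], this is the coorbit space $\operatorname{Co}(Y)$, with control weight $(e+|\cdot|)^{3s}$.

The operator $VV^*$ is a bounded projection of $Y$ onto $V(X)$. Hence $X$ is a separable, reflexive Banach space, and $V^*:Y\to X$ is bounded. The estimate $|Vf|\le|Vf|*\Phi$ and Lemma 2.2 give $X\hookrightarrow M^r$ for $2<r\le\infty$. Finally, $\|f\|_X\le\|f\|_{L^2}$, and $L^2$ is dense in $X$, as is seen by truncating $Vf$.

For a bounded operator $A$ on $X$, define its *kernel* by
$$A(z,w)=V(Ag_w)(z).$$
It is continuous, and $|A(z,w)|\lesssim\|A\|$. The identity has kernel $K$. For $\psi\in L^\infty(\mathbb R^n)$, let $\mathcal M_\psi f=V^*(\psi Vf)$. Then $\|\mathcal M_\psi\|\lesssim\|\psi\|_\infty$ and $\mathcal M_1=\mathrm{id}$.

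**Lemma 2.3.** *For bounded operators $A,B$ on $X$ and $F\in Y$,*
$$\int|A(z,y)F(y)|\,dy\lesssim\|A\|\|F\|_Y,\qquad(A\mathcal M_\psi B)(z,w)=\int A(z,y)\psi(y)B(y,w)\,dy .$$

*Proof.* If $F$ has compact support, then $V^*F$ is a Bochner integral in $X$, so that
$$V(AV^*F)(z)=\int A(z,y)F(y)\,dy .$$
The left side is $O(\|A\|\|F\|_Y)$. Multiplying $F$ by a unimodular function and using monotone convergence proves the first claim. By dominated convergence, the displayed identity then holds for all $F\in Y$. Take $F=\psi V(Bg_w)$. ∎

## 3. Off-diagonal decay of bounded operators

This section shows that a bounded operator on $X$ cannot, on average, move between different positions of the cubes in both directions.

Fix $m$, and abbreviate $L=L_m$, $T=T_m$, $N=N_m$, $a_k=a_{m,k}$. Define
$$U(z)=\sum_{k\in I_m}u\big((z-a_k)/L\big).$$
The summands have disjoint supports, so $U$ also has property (2.2).

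**Proposition 3.1.** *For all bounded operators $A,B$ on $X$,*
$$\iint_{|U(z)-U(w)|\ge2/9}|A(z,w)B(w,z)|\,dz\,dw\lesssim L^{-1}N^{n+1}\|A\|\|B\|.$$

*Proof.* The proof has three steps.

**Step 1** *(Reduction).* Put $\tau_i=\sum_{l\le i}\sum_{j\ge l}U_j\ge0$. For $x\in Q_m$, the value $\tau_i(a_k+x)$ does not depend on $k$, and
$$\prod_{l\le i}N^{\frac12-\frac1{p_l(m,x)}}=e^{T\tau_i(a_k+x)}.\tag{3.1}$$
With $\tau_{-1}=0$ and $\tau_{n+1}=\tau_n$, one has $U_j=2\tau_j-\tau_{j-1}-\tau_{j+1}$. Hence $|U(z)-U(w)|\ge2/9$ implies $|\tau_i(z)-\tau_i(w)|\ge1/18$ for some $i$.

Since $A$ and $B$ may be interchanged, it suffices to fix $i$ and integrate over the set where $\tau_i(w)-\tau_i(z)\ge1/18$. There, $w=a_k+x$ with $|x|\le3L$. Fix such an $x$, with $t:=\tau_i(a_k+x)\ge1/18$, and set
$$Z=\{z:\tau_i(z)\le t-1/18\},\qquad H_k=V(Ag_{a_k+x}).$$
By Lemma 2.3,
$$\int_Z|A(z,a_k+x)B(a_k+x,z)|\,dz\lesssim\|B\|\,\|1_ZH_k\|_Y .$$
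Partition $I_m$ into slices $J$ of cardinality $\nu=N^{i+1}$ by fixing $k_{i+1},\dots,k_n$. It will be shown that
$$\frac1\nu\sum_{k\in J}\|1_ZH_k\|_Y\lesssim L^{-n-1}\|A\|.\tag{3.2}$$
Summation over the slices and integration over $|x|\le3L$ then prove the proposition.

**Step 2** *(Upper bound for a square function).* Let $S=(\sum_{k\in J}|H_k|^2)^{1/2}$, and let $\varepsilon_k$ be independent random signs. Khintchine's inequality, applied pointwise, gives
$$\|S\|_Y\lesssim\mathbb E\Big\|\sum_{k\in J}\varepsilon_kH_k\Big\|_Y\le\|A\|\,\Big\|\sum_{k\in J}\Phi(\cdot-a_k-x)\Big\|_Y .$$
Note that $\Phi\le1_{[-1,1]^n}*\Phi^\sharp$ for the rapidly decreasing function $\Phi^\sharp(z)=\sup_{|y|\le1}\Phi(z+y)$. By Lemma 2.2, Lemma 2.1(2) and (3.1), it follows that
$$\|S\|_Y\lesssim\|A\|\Big\|\sum_{k\in J}1_{a_k+x+[-1,1]^n}\Big\|_Y\lesssim\|A\|\,\|1_J\|_{m,x}=\|A\|\,\nu^{1/2}e^{-Tt}.\tag{3.3}$$

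**Step 3** *(Lower bound).* This step shows that
$$\Big(\sum_{k\in J}\|1_ZH_k\|_Y^2\Big)^{1/2}\le L\,e^{T(t-1/18)}\|S\|_Y.\tag{3.4}$$
It suffices to compare the integrands in (2.4).

- On $\Omega$, the inequality holds with constant $1$.
- For $m'<m$, Lemma 2.1(1) gives the constant $L_{m'}^s\le L$.
- For $m'>m$, Lemma 2.1(3) with index $0$, together with (2.3) and $\nu\le N_{m'-1}^{n+1}$, gives the constant $e^{1/2}\le L$.
- For $m'=m$ and $y\in Q_m$, either all or none of the points $a_k+y$ belong to $Z$. If all do, then Lemma 2.1(3) with index $i$ and (3.1) give the constant $e^{T\tau_i(a_k+y)}\le e^{T(t-1/18)}$.

Since $t\ge1/18$, this proves (3.4). By the Cauchy–Schwarz inequality, (3.3) and (3.4), the left side of (3.2) is $O(Le^{-T/18}\|A\|)$. As $e^{T/18}=L^{n+2}$, the claim follows. ∎

## 4. Cyclic cochains and lattice structure

This section proves Theorem 1.1. The Chern number is almost additive over an unconditional decomposition and vanishes on operators of rank one, but it does not vanish on the identity.

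### 4.1. Almost additivity

A bounded $(n+1)$-linear form $\varphi$ on a real or complex Banach algebra is called a *cyclic cochain* if it is invariant under cyclic permutations of its arguments. (Recall that $n$ is even.) Its coboundary is
$$b\varphi(A_0,\dots,A_{n+1})=\sum_{j=0}^n(-1)^j\varphi(A_0,\dots,A_jA_{j+1},\dots,A_{n+1})-\varphi(A_{n+1}A_0,A_1,\dots,A_n).$$
Write $\varphi[A]=\varphi(A,\dots,A)$.

If $b\varphi=0$ and the algebra is complex and unital, then $q\mapsto\varphi[q]$ on idempotents is the restriction of a homomorphism defined on $K_0$ [C, Chapter III.3, Proposition 2]. In particular, $\varphi[q+q']=\varphi[q]+\varphi[q']$ for idempotents with $qq'=q'q=0$. The following quantitative version is independent of the number of summands.

**Lemma 4.1.** *Let $\varphi$ be a cyclic cochain. Let $(q_i)$ be finitely many idempotents with $q_iq_j=0$ for $i\ne j$, and suppose that the sum of each subfamily has norm at most $C_0$. Then*
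$$\Big|\varphi\Big[\sum_iq_i\Big]-\sum_i\varphi[q_i]\Big|\lesssim C_0^{n+2}\|b\varphi\|.$$

*Proof.* First consider two idempotents $q_1,q_2$. Let $e_1,e_2$ be the minimal idempotents of the algebra $\mathbb C^2$. The cyclic cochains $\psi$ on $\mathbb C^2$ form a finite-dimensional space, on which the linear functional $\psi[e_1+e_2]-\psi[e_1]-\psi[e_2]$ vanishes whenever $b\psi=0$. This functional is therefore $O(\|b\psi\|)$. Applying this to $\psi(e_{i_0},\dots,e_{i_n})=\varphi(q_{i_0},\dots,q_{i_n})$ proves the claim for two idempotents.

In general, let $\omega_i$ be independent and uniformly distributed in $[0,1]$. For $t\in[0,1]$, put
$$\rho(t)=\mathbb E\,\varphi\Big[\sum_{\omega_i<t}q_i\Big]=\sum_{i_0,\dots,i_n}t^{\#\{i_0,\dots,i_n\}}\varphi(q_{i_0},\dots,q_{i_n})=\sum_{k=1}^{n+1}\rho_kt^k .$$
Then $\rho(1)=\varphi[\sum q_i]$ and $\rho_1=\sum\varphi[q_i]$. Apply the first part to $\sum_{\omega_i<t}q_i$ and $\sum_{t\le\omega_i<2t}q_i$, and take expectations. This gives
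$$\Big|\sum_{k\ge2}(2^k-2)\rho_kt^k\Big|=|\rho(2t)-2\rho(t)|\lesssim C_0^{n+2}\|b\varphi\|,\qquad0\le t\le\tfrac12 .$$
All norms on the polynomials of degree at most $n+1$ are equivalent. Hence $|\rho_k|\lesssim C_0^{n+2}\|b\varphi\|$ for $k\ge2$, and the lemma follows. ∎

### 4.2. A sequence of cochains

Keep the notation of Section 3. Let $\beta(t)=\chi(3t-1)$, and define $\theta=\beta\circ u$ and $\Theta=\beta\circ U$ coordinatewise. Both maps have compact support. For bounded operators on $X$, put
$$\varphi_m(A_0,\dots,A_n)=\frac1{N^{n+1}}\int A_0(z_0,z_1)A_1(z_1,z_2)\cdots A_n(z_n,z_0)\det\big(\Theta(z_0),\dots,\Theta(z_n)\big)\,dz_0\cdots dz_n.\tag{4.1}$$
Since $n$ is even, $\varphi_m$ is a cyclic cochain.

If $qf=\lambda(f)f_0$ has rank one, then the product of kernels in $\varphi_m[q]$ equals $\prod_jVf_0(z_j)\lambda(g_{z_j})$. This is symmetric in the variables, while the determinant is alternating. Therefore
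$$\varphi_m[q]=0\quad\text{whenever }q\text{ has rank one}.\tag{4.2}$$

**Lemma 4.2.** *$\|b\varphi_m\|\lesssim L_m^{-1}$.*

*Proof.* Let $\|A_j\|\le1$. Lemma 2.3 with $\psi=1$ and expansion of a determinant along its first row give
$$b\varphi_m(A_0,\dots,A_{n+1})=-\frac1{N^{n+1}}\int\prod_{j=0}^{n+1}A_j(z_j,z_{j+1})\,\det\begin{pmatrix}1&\cdots&1\\\Theta(z_0)&\cdots&\Theta(z_{n+1})\end{pmatrix}dz_0\cdots dz_{n+1},$$
where $z_{n+2}=z_0$. In each term of the determinant, all variables but one range over a compact set. Thus each term is absolutely integrable by Lemma 2.3.

Partition $\mathbb R^n$ into the sets $E_\alpha=\{z:\lfloor9U(z)\rfloor=\alpha\}$, where $\alpha\in\{0,\dots,9\}^{n+1}$. Consider the integral over $E_{\alpha_0}\times\dots\times E_{\alpha_{n+1}}$.

Suppose first that $|\alpha_j-\alpha_0|\le2$ for all $j$. Then $|U(z_j)-U(z_0)|<1/3$. By (2.2), some coordinate $U_i(z_0)$ is $0$ or $1$, and so $\Theta_i$ takes the same value at all the points $z_j$. The determinant vanishes.

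Otherwise, $|\alpha_j-\alpha_0|\ge3$ for some $j$. Expand the determinant into $(n+2)!$ products $\pm\prod_l\psi_l(z_l)$, where $|\psi_l|\le1_{E_{\alpha_l}}$. By Lemma 2.3, integration over all variables except $z_0$ and $z_j$ turns each term into
$$\pm\iint\psi_0(z)\psi_j(w)A(z,w)B(w,z)\,dz\,dw,$$
with
$$A=A_0\mathcal M_{\psi_1}A_1\cdots\mathcal M_{\psi_{j-1}}A_{j-1},\qquad B=A_j\mathcal M_{\psi_{j+1}}A_{j+1}\cdots\mathcal M_{\psi_{n+1}}A_{n+1}.$$
Here $\|A\|,\|B\|\lesssim1$, and $|U(z)-U(w)|\ge2/9$ wherever the integrand is nonzero. Proposition 3.1 bounds this term by $O(L^{-1}N^{n+1})$. The number of terms depends only on $d$. ∎

**Lemma 4.3.** *$\lim_{m\to\infty}\varphi_m[\mathrm{id}]=\pm(n+1)\,d!\,(i/2\pi)^d$.*

*Proof.* **Step 1** *(Scaling limit).* Substitute $z_j=z_0+w_j$ in (4.1). By (2.1), the product of kernels does not depend on $z_0$ and equals
$$\mathcal K(w)=K(0,w_1)K(w_1,w_2)\cdots K(w_n,0).$$
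Subtract the first column of the determinant from the others, and write $z_0=a_k+Lx$ with $|x|\le3$. Then $\varphi_m[\mathrm{id}]$ is the average over $k\in I_m$ of
$$\int\mathcal K(w)\int_{|x|\le3}\det\Big(\theta(x),\ \big(L[\Theta(a_k+Lx+w_j)-\theta(x)]\big)_{j=1}^n\Big)\,dx\,dw .$$
The determinant is $O(\prod_j|w_j|)$, since $\Theta$ is $6/L$-Lipschitz. Once $L\ge\max_j|w_j|$, one has $\Theta(a_k+Lx+w_j)=\theta(x+w_j/L)$ for all $k$. As $\theta$ is differentiable almost everywhere, dominated convergence shows that $\varphi_m[\mathrm{id}]\to\kappa_1\kappa_2$, where
$$\kappa_1=\int\det(\theta,\partial_1\theta,\dots,\partial_n\theta)\,dx,\qquad\kappa_2=\int\mathcal K(w)\det(w_1,\dots,w_n)\,dw .$$

**Step 2** *(The factor $\kappa_1$).* Expansion along the first column and Stokes' theorem for compactly supported Lipschitz functions give
$$\kappa_1=(n+1)\int\theta_0\,d\theta_1\wedge\dots\wedge d\theta_n .$$
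Where $\theta_0\neq0$, one has $\theta_j(x)=\beta(x_j)$ for $j\ge1$. The function $\prod_j\beta'(x_j)$ has integral one and is supported in $[0,1]^n$, where $\theta_0=1$. Hence $\kappa_1=n+1$.

**Step 3** *(The factor $\kappa_2$).* On the Schwartz space, let $D_jf=\int z^{(j)}\langle f,g_z\rangle g_z\,dz$, where $z^{(j)}$ is the $j$-th coordinate of $z$. For $j\le d$, Fourier inversion gives
$$D_jf(t)=f(t)\int x_j|g(t-x)|^2dx=t_jf(t).$$
Conjugation by the Fourier transform gives $D_{d+j}=(2\pi i)^{-1}\partial_j$. Thus $[D_j,D_{d+j}]=i/2\pi$, and all other pairs commute. Grouping the factors in pairs yields
$$\kappa_2=\sum_{\sigma}\operatorname{sgn}(\sigma)\langle D_{\sigma(1)}\cdots D_{\sigma(n)}g,g\rangle=d!\,\operatorname{Pf}\big(([D_j,D_l])_{j,l}\big)=\pm d!\,(i/2\pi)^d ,$$
where $\sigma$ runs over the permutations of $\{1,\dots,n\}$. ∎

### 4.3. Proof of Theorem 1.1

Assertion (1) was shown in Section 2.4. By [VV, Proposition 6.11, Theorem 6.14], the identity of $X$ factors through $Y_{\rm seq}(\Lambda)$ for a suitable $\Lambda$. This space is normed by $\|\sum_\lambda|c_\lambda|1_{\lambda+(-1,1)^n}\|_Y$. Its unit vectors form an unconditional basis, by dominated convergence in $Y$. This proves (2).

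For (3), suppose that $X$ is isomorphic to a complex Banach lattice. Being separable and reflexive, this lattice is order continuous and has a weak unit. It can therefore be represented as a solid function space over a probability space $(\Sigma,\mu)$ [LT, Vol. II, Theorem 1.b.14]. Multiplication by indicator functions gives projections $q(E)$ on $X$ with the following properties.

- The map $q$ is finitely additive, $q(\Sigma)=\mathrm{id}$, and $q(E)q(E')=q(E\cap E')$.
- There is $C_0$ such that $\|\sum c_iq(E_i)\|\le C_0$ for disjoint sets $E_i$ and $|c_i|\le1$.
- For each $f\in X$, $q(E)f\to0$ as $\mu(E)\to0$.
- If $E$ is an atom, then $q(E)$ has rank one.

Fix $m$. For $j\in\mathbb N$, choose a finite partition $\mathcal P_j$ of $\Sigma$ into atoms and sets of measure less than $1/j$. Let $\mathcal P_j'$ consist of the latter sets. The second property gives $\sum_{E\in\mathcal P_j'}|q(E)(z,w)|\lesssim C_0$. Consequently,
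$$\sum_{E\in\mathcal P'_j}|q(E)(z_0,z_1)\cdots q(E)(z_n,z_0)|\lesssim C_0^n\sup_{\mu(E)<1/j}\|q(E)g_{z_1}\|_X .$$
The right side is bounded and tends to zero for each $z_1$. The integral (4.1) extends over a compact set, so dominated convergence and (4.2) show that
$$\sum_{E\in\mathcal P_j}\varphi_m[q(E)]\to0\qquad(j\to\infty).$$
Lemmas 4.1 and 4.2 now give $|\varphi_m[\mathrm{id}]|\lesssim C_0^{n+2}L_m^{-1}$. For $m\to\infty$, this contradicts Lemma 4.3. ∎

## 5. Real scalars

This section proves Theorem 1.2. The two cases reflect whether the limit in Lemma 4.3 is real or purely imaginary.

### 5.1. Even dimensions

For a bounded real-linear operator $A$ on $X$, let $A(z,w)$ be the real $2\times2$ matrix of the map $\zeta\mapsto V(A(\zeta g_w))(z)$ on $\mathbb C=\mathbb R^2$.

Every real-linear functional is the real part of a complex-linear one. Hence Lemma 2.3 holds for real $\psi$, with matrix products and matrix norms. The proof of Proposition 3.1 uses only real signs. Applied to both $g_{a_k+x}$ and $ig_{a_k+x}$, it gives the same estimate for the matrix norms.

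Define $\varphi_m$ by (4.1), using the trace of the product of the matrix kernels. This is a real cyclic cochain, and the proof of Lemma 4.2 applies unchanged. If $qf=\lambda(f)f_0$ has real rank one, then the trace in $\varphi_m[q]$ is $\prod_j\lambda(Vf_0(z_j)g_{z_j})$. This is symmetric, so (4.2) holds.

If $X$ were isomorphic to a real Banach lattice, the argument of Section 4.3, with real $c_i$, would thus give $\varphi_m[\mathrm{id}]\to0$. However, multiplication by $\zeta\in\mathbb C$ has real trace $2\operatorname{Re}\zeta$. The limit of $\varphi_m[\mathrm{id}]$ is therefore twice the real part of the limit in Lemma 4.3, which is nonzero for even $d$. ∎

### 5.2. Dimension one

Choose a real, even $\phi\in C_c^\infty(\mathbb R)$ supported in $[-\frac12,\frac12]$ with $\sum_k\phi(t-k/2)^2=2$. Put
$$\phi_{k,l}(t)=i^{k+l}e^{2\pi ilt}\phi(t-k/2),\qquad k,l\in\mathbb Z.$$
These functions form an orthonormal basis of $L^2(\mathbb R)$ for the real inner product $\operatorname{Re}\langle\cdot,\cdot\rangle$. This is a known variant of the Wilson construction [DJJ, LAB]; here is a short verification.

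For $f\in C_c(\mathbb R)$ and $c_{k,l}=\langle f,\phi_{k,l}\rangle$, Parseval's identity gives $\sum|c_{k,l}|^2=2\|f\|_2^2$. Poisson summation gives
$$\sum_{k,l}c_{k,l}^2=\sum_{j,k}(-1)^k\int f(t)f(j+\tfrac12-t)\,\phi(t-\tfrac k2)\,\phi\big(t-\tfrac{2j+1-k}2\big)\,dt=0,$$
since the terms with indices $k$ and $2j+1-k$ cancel. Hence $\sum(\operatorname{Re}c_{k,l})^2=\|f\|_2^2$. As $\|\phi_{k,l}\|_2=1$, the system is an orthonormal basis.

The functions $|V\phi_{k,l}|$ are the translates of the rapidly decreasing function $|V\phi|$ along $\Lambda=\frac12\mathbb Z\times\mathbb Z$. So $(\phi_{k,l})$ is a system of molecules, and its analysis and synthesis operators are bounded between $X$ and $Y_{\rm seq}(\Lambda)$ [VV, Proposition 6.11]. By solidity, the maps
$$f\mapsto\sum_{(k,l)\in E}\operatorname{Re}\langle f,\phi_{k,l}\rangle\phi_{k,l},\qquad E\subseteq\mathbb Z^2\text{ finite},$$
are uniformly bounded projections on $X$. The real span of the $\phi_{k,l}$ is dense in $L^2$, hence in $X$. They therefore form an unconditional basis over $\mathbb R$. ∎

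## 6. Coorbit spaces without maximal functions

This section proves Theorem 1.3, in the notation of [VV].

Let $G$ be second countable, and let $Q$ be a symmetric, open, relatively compact unit neighborhood. Write $M^LF(x)=\operatorname{ess\,sup}_{xQ}|F|$ and $M^RF(x)=\operatorname{ess\,sup}_{Qx}|F|$. The spaces $W^L(Y)$ and $W(L^p_w)$ are quasi-normed by $\|M^LF\|_Y$ and $\|M^LM^RF\|_{L^p_w}$.

For $0<p\le1$, a *$p$-weight* is a measurable submultiplicative $w\ge1$ with $w(x)=w(x^{-1})\Delta(x^{-1})^{1/p}$. A solid $p$-normed quasi-Banach function space $Y$ is *$L^p_w$-compatible* if left and right translations are bounded on $Y$ and
$$W^L(Y)*W(L^p_w)\hookrightarrow W^L(Y)\hookrightarrow L^\infty_{1/w}.$$
The vector $g$ is *admissible* if $V_g$ is an isometry into $L^2(G)$. The space $\mathcal R_w$ is the antidual of $\mathcal H^1_w=\{h\in\mathcal H_\pi:V_gh\in L^1_w\}$, and $\operatorname{Co}(Y)=\{f\in\mathcal R_w:V_gf\in W^L(Y)\}$.

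The following facts are taken from [VV, §§2.6, 4.1, Lemmas 3.3, 4.3 and 4.6].

- The function $|V_gg|$ is continuous, and $M^L(V_gg)\in W(L^p_w)$.
- The space $\mathcal H^1_w$ is $\pi$-invariant. For $f\in\mathcal R_w$ and $h\in\mathcal H_w^1$, one has $V_gf\in L^\infty_{1/w}$ and $|V_hf|\le|V_gf|*|V_hg|$.
- For $\Psi\in W(L^p_w)$, one has $\int|\Psi(x^{-1})|w(x)\,dx\lesssim\|\Psi\|_{W(L^p_w)}$.

The truncated envelope in Step 1 is borrowed from [RVV].

*Proof of Theorem 1.3.* Since $W^L(Y)\hookrightarrow Y$, it suffices to show $\|F\|_{W^L(Y)}\lesssim\|F\|_Y$ whenever $f\in\mathcal R_w$ and $F=|V_gf|\in Y$.

**Step 1** *(A small envelope).* Let $\Psi=\min\{\varepsilon,2M^L(V_gg)\}$. By dominated convergence, $\|\Psi\|_{W(L^p_w)}\to0$ as $\varepsilon\to0$. Hence $\varepsilon>0$ can be fixed so that $\mathcal TH=H*\Psi$ has norm at most $1/2$ on both $W^L(Y)$ and $L^\infty_{1/w}$.

Since
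$$\min_{|\zeta|=1}\|g-\zeta\pi(u)g\|^2=2\|g\|^2-2|V_gg(u)|,$$
there is an open unit neighborhood $O\subseteq Q$ with the following property. For each $u\in O$, some vector $h=g-\zeta\pi(u)g$ with $|\zeta|=1$ satisfies $\|g\|\|h\|\le\varepsilon$. For this vector, $|V_hg|\le\Psi$. Therefore
$$F(y)\le F(yu)+|V_hf(y)|\le F(yu)+\mathcal TF(y),\qquad y\in G,\ u\in O.\tag{6.1}$$

**Step 2** *(A locally controlled minorant).* Put $H=\max\{F-\mathcal TF,0\}$. By (6.1), $H(y)\le F(yu)$ for all $u\in O$.

Cover $\overline Q$ by finitely many sets $x_jO^{-1}$. If $y\in xQ$, then $xx_j\in yO$ for some $j$, and so $H(y)\le F(xx_j)$. Thus
$$M^LH\le\sum_jF(\cdot\,x_j),\qquad\text{and hence}\qquad\|H\|_{W^L(Y)}\lesssim\|F\|_Y .$$

**Step 3** *(Iteration).* From $F\le H+\mathcal TF$ and the positivity of $\mathcal T$, it follows that
$$F\le\sum_{k<l}\mathcal T^kH+\mathcal T^lF\qquad(l\in\mathbb N).$$
The last term tends to zero in $L^\infty_{1/w}$, so $F\le\sum_{k\ge0}\mathcal T^kH$ almost everywhere. The space $W^L(Y)$ is solid, complete and $p$-normed. By [VV, Lemma A.2], $F\in W^L(Y)$ and
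$$\|F\|^p_{W^L(Y)}\le\sum_{k\ge0}2^{-kp}\|H\|^p_{W^L(Y)}\lesssim\|F\|_Y^p .\qquad∎$$
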